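\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\CP}{\mathbf{C}P^2}
\newcommand{\vk}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}

\newtheorem{theorem}{Theorem}
\newtheorem{propos}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\begin{document}

\title{Two or infinitely many periodic motions\\ in mechanical systems with gyroscopic forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that a closed connected hypersurface in $\bR^4$ on which the linearized characteristic flow rotates in the positive direction carries either exactly two or infinitely many closed orbits. The hypersurface is not assumed to be of contact type, and the orbits may be degenerate. The same alternative follows for a system on the 2-sphere with nowhere vanishing gyroscopic form, on every regular energy level where all motions have conjugate points. For a rigid body in an arbitrary axially symmetric field, it holds on each component of every regular energy level once the momentum constant exceeds an explicit bound.
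\end{abstract}

\section{Introduction}

Reduction by a symmetry group turns a natural mechanical system into a system with gyroscopic forces. For a rigid body in an axially symmetric field, Kharlamov \cite{Kh} computed the gyroscopic form on the Poisson sphere and found that it has no zeros. The problem of periodic motions of prescribed energy in such systems goes back to Novikov and Kozlov \cite{Nov,Koz}. Its difficulty is that the action of a closed curve does not control its period. In particular, an energy level need not be of contact type, even for a positive gyroscopic form \cite{Ben}.

On three-dimensional levels of contact type the answer is known. Following the work of Hofer, Wysocki and Zehnder \cite{HWZ}, it was proved in \cite{CGHHL} that a Reeb flow has two or infinitely many closed orbits if its contact structure has torsion first Chern class. By the recent preprint \cite{Bir}, every Reeb flow has a Birkhoff section. Without the contact condition, almost every compact level in $\bR^4$ has a closed orbit \cite{Str}, and even two \cite{Pra}, but an individual smooth level may have none \cite{Sei}. For an individual magnetic level, positivity conditions of curvature type give one closed orbit \cite{BT,GG,Ass}, and a positive field on a convex sphere has two \cite{Sch}. The alternative ``two or infinitely many'' was obtained for positive fields at low energies by verifying the contact condition \cite{Ben}.

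Here we prove this alternative with the contact condition replaced by positivity of the rotation of the linearized flow (Theorem~\ref{th1}). For a mechanical system this means only that every motion has conjugate points (Theorem~\ref{th2}). For a rigid body it follows from one inequality for the momentum constant (Theorem~\ref{th3}). Levels containing a motion without conjugate points are not covered, so the unconditional existence problem is not settled here.

The proof uses holomorphic curves in $\bR\times Y$, where $Y$ is the level. If $Y$ is not of contact type, the slices of such a curve may have unbounded length; these are the feral curves of Fish and Hofer \cite{FH}. We show that positive rotation excludes this behaviour, and that a closed orbit of positive action occurs in a curve of degree $d$ with multiplicity $O(d)$. The idea of bounding a period by an index comes from \cite{BT,GG}, and the winding numbers from \cite{HWZ2}. Curves with many point constraints and sublinear energy are used to construct cross-sections of Reeb flows in \cite{Bir}. The last step, from a cross-section to the count of orbits, is known in the contact case \cite{CDR}.

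\section{Positive hypersurfaces}\label{s2}

Let $\bR^4=\bC^2$ carry the standard form $\omega=d\tau$, and let $Y\subset\bR^4$ be a smooth closed connected hypersurface. Let $X$ be a positive multiple of $i$ times the outer normal; it spans the kernel of $\omega|_Y$. The flow of $X$ acts on the plane bundle $\xi=TY/\bR X$. The angle of a nonzero vector $v\in\xi$ is
\begin{equation}\label{angle}
 \theta(v)=\arg\det\nolimits_{\bC}(X,v).
\end{equation}

\textbf{Definition.} The hypersurface $Y$ is \textbf{positive} if there is $T>0$ such that in time $T$ the linearized flow increases the angle of every nonzero vector of $\xi$.

By compactness the angle then grows at least linearly, so the definition does not depend on the choice of time. Closed orbits are simple unless stated otherwise. For a closed orbit $\gamma$ we denote by $A(\gamma)=\oint_\gamma\tau$ its action and by $\rho(\gamma)>0$ its rotation number, that is, the mean increment of $\theta/2\pi$ per period. Both are multiplied by $m$ for the $m$-fold cover.

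\begin{theorem}\label{th1}
A positive hypersurface has either exactly two or infinitely many closed orbits. In the first case $H^1(Y;\bQ)=0$.
\end{theorem}

Positive hypersurfaces need not be of contact type. Take a sphere $H(x_1,x_2)=0$, where $x_j=|z_j|^2/2$ and $H$ increases outwards. It is positive if $\partial_1H+\partial_2H>0$. This allows $\tau(X)=x_1\partial_1H+x_2\partial_2H$ to vanish on an invariant torus, which is incompatible with the contact condition.

The proof of Theorem~\ref{th1} is completed in Section~\ref{s7}. We first make the rotation positive at each instant.

\begin{lemma}\label{frame}
There is a complex $1$-form $w$ on $Y$ such that $w(X)=0$, $\omega|_Y=\re w\wedge\im w$, the angle $\arg w$ is homotopic to $\theta$, and
\begin{equation}\label{S}
 L_Xw=iSw,
\end{equation}
where $S$ is a field of positive definite symmetric operators on $\bC=\bR^2$.
\end{lemma}

\begin{proof}
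The statement is invariant under changes of time. Average $\theta$ along the linearized flow over $[0,T]$. We get an angular coordinate $\vartheta$ on the fibres which is homotopic to $\theta$ and has positive derivative along the flow. Choose a section $e$ of $\xi$ with $\vartheta(e)=0$ and put $y(v)=\omega(e,v)$. Then $\dot y(e)>0$, and we change time so that $\dot y(e)=1$. Now $\omega=\dot y\wedge y$ on $\xi$, and the invariance of $\omega$ gives $\ddot y+Ry=0$ for a function $R$ on $Y$. Every solution has infinitely many zeros in both directions.

Along an orbit, let $y_s$ be the solution with $y_s(s)=0$, $\dot y_s(s)=1$, and let $\sigma(t)<t$ be the nearest time conjugate to $t$. The function $\sigma$ is smooth and increasing. The formula $b(t)=\int_{\sigma(t)}^ty_s(t)\,ds$ defines a smooth positive function on $Y$, and
\[
 \ddot b+Rb=1-\dot\sigma(t)\,\dot y_{\sigma(t)}(t)>0 .
\]
The form $w=(b\dot y-\dot by)+iy/b$ satisfies \eqref{S} with $S=\mathop{\rm diag}\bigl(b^{-2},\,b(\ddot b+Rb)\bigr)$.
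\end{proof}

Until the end of Section~\ref{s7} we suppose that $Y$ is positive and has finitely many closed orbits $\gamma_1,\dots,\gamma_r$, where $r\ge0$. Their union is denoted by $\Gamma$. Choose disjoint tubes $N_j$ about them, framed by $w$, and a 1-form $\lambda$ with $\lambda(X)>0$ such that
\begin{equation}\label{lam}
 d\lambda=\omega\ \text{ on }N_j,\qquad \oint_{\gamma_j}\lambda=\rho(\gamma_j).
\end{equation}
To obtain $\lambda$, add a suitable closed form to $\tau$ near $\gamma_j$ and use a partition of unity. We normalize $X$ by $\lambda(X)=1$. Thus the period of $\gamma_j$ equals its rotation number.

A \textbf{perturbation} is a hypersurface $Y'$ which is $C^\infty$-close to $Y$. We identify it with $Y$ and give it data $\tau'$, $\lambda'=\lambda+\tau'-\tau$, $X'$, $w'$ close to those of $Y$. Lemma~\ref{frame} and the first equality in \eqref{lam} remain true. We call $Y'$ \textbf{admissible} if it has closed orbits $\gamma_j'$ close to the $\gamma_j$, and if all its closed orbits and their covers are non-degenerate. Such perturbations exist arbitrarily close to $Y$: first change the 2-jet of $Y$ along $\Gamma$, then apply the Kupka--Smale theorem \cite{Rob}. An admissible perturbation has finitely many closed orbits below any given period.

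\section{Ends of holomorphic curves}\label{s3}

This section applies to $Y$ and to its admissible perturbations. Let $a$ be the first coordinate on $\bR\times Y$. Let $J$ be the almost complex structure for which $\eta=da+i\lambda$ and $w$ are complex linear. A \textbf{curve} is a proper $J$-holomorphic map of a Riemann surface $\Sigma$, with compact or empty boundary, which is nonconstant on each component. Its area form is $da\wedge\lambda+\omega$, and both terms are nonnegative. We call
\[
 E=\int_\Sigma\omega,\qquad \ell(b)=\oint_{\{a=b\}}\lambda
\]
its \textbf{action} and its \textbf{length} at a regular height $b$. A component of zero action is \textbf{trivial}. A trivial component without boundary is a branched cover of $\bR\times\gamma$ for a closed orbit $\gamma$.

There is a constant $K$ such that
\begin{equation}\label{dlam}
 |d\lambda(v,Jv)|\le K\bigl(|\eta(v)||w(v)|+|w(v)|^2\bigr).
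\end{equation}
The Stokes formula and the Gronwall inequality therefore give
\begin{equation}\label{gron}
 \ell(b)\le(\ell(b_0)+2KE)\,e^{2K|b-b_0|}
\end{equation}
if there is no boundary between the two heights. In particular, suppose that a compact piece of a curve attains an extremum of $a$ at distance at least $1$ from the heights of its boundary. By \eqref{gron}, its area within distance $1$ of this height is at most a constant times its action. By the monotonicity lemma for area, \emph{its action is at least a constant $\hbar>0$}.

Let $\bar\ell$ be the convolution of $\ell$ with a fixed bump function of integral $1$. It is continuous, and by \eqref{gron} it is bounded together with $\ell$. Let $\Lambda$ be the set of finite sums of periods of closed orbits, including $0$. This set is closed and discrete. On a trivial curve $\bar\ell$ is a constant from $\Lambda$.

We use two known results. The first is Gromov compactness in its target-local form \cite{Fish,FHex}. Curves with bounded genus and locally bounded area, for converging almost complex structures, have a subsequence converging to a curve. The convergence is that of currents and of supports. Moreover, away from a discrete set of nodes, each compact subsurface of the limit embeds in the approximating surfaces so that the maps converge smoothly. The second is the asymptotic curvature bound of Fish and Hofer \cite{FH}. Outside a compact set, a curve of finite action and finite topological type is an immersion with bounded second fundamental form.

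\begin{propos}\label{ends}
Let a curve have finite action and finite topological type, and let $\ell$ be bounded as $a\to+\infty$. Then $\ell$ is also bounded as $a\to-\infty$, and every end is asymptotic to a cover of a closed orbit. If $\Sigma$ is connected, nontrivial and without boundary, then
\begin{equation}\label{wind}
 \sum_{\text{\rm negative ends}}\lceil\rho\rceil\ \le\sum_{\text{\rm positive ends}}\lfloor\rho\rfloor-\chi(\Sigma),
\end{equation}
where $\rho$ denotes the rotation number of the asymptotic cover.
\end{propos}

\begin{proof}
It is enough to consider a nontrivial component. By \eqref{S}, $dw-\lambda\wedge iSw$ is a multiple of $w\wedge\bar w$. Hence, in a conformal coordinate $s+it$, the function $\zeta=w(\partial_s)$ locally satisfies $|\bar\partial\zeta|\le C|\zeta|$. Its zeros are thus isolated and of positive index.

Fix an end. Since the curvature is bounded and the action is finite, $w$ tends to zero uniformly on its unit tangent vectors. So far out on the end there are tangent fields $e_1,e_2$ with $\eta(e_1)=1$, $\eta(e_2)=i$, and the slices are circles tangent to $e_2$. Put $g=w(e_1)$; then $g\to0$. By \eqref{dlam}, $d\lambda(e_1,e_2)$ and $[e_1,e_2]$ are $O(|g|)$. Evaluating $dw(e_1,e_2)$, we get
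\[
 e_1g+i\,e_2g=-Sg+O(|g|^2).
\]
Let $W(a)$ be the winding number of $g$ along a slice. It is nondecreasing in $a$. The function $G(a)=\oint\log|g|\,\lambda$ is continuous and nonpositive, and between the heights of the zeros
\begin{equation}\label{G}
 G'(a)=2\pi W(a)-\oint\Bigl(\re\frac{Sg}{g}+O\bigl(|g|\,\bigl|\log|g|\bigr|\bigr)\Bigr)\lambda .
\end{equation}
Since $S$ is positive definite, far out on the end the last integral lies between $c\,\ell(a)$ and $C\ell(a)$, where $c>0$.

On a negative end the inequality $G'\le-1$ cannot hold for all sufficiently negative $a$, because $G\le0$. So $c\,\ell\le2\pi W+1$ along a sequence $a\to-\infty$. As $W$ is monotone, $W$ is eventually constant and $\ell$ is bounded along this sequence. On a positive end, \eqref{G} and the boundedness of $\ell$ show in the same way that $W$ is eventually constant.

Take any heights tending to infinity along the end at which $\bar\ell$ is bounded. By \eqref{gron}, the corresponding translates subconverge to a trivial curve. So all finite limit values of $\bar\ell$ lie in $\Lambda$. Since $\Lambda$ is discrete and $\bar\ell$ is continuous, $\bar\ell$ converges. Since closed orbits of bounded period are finite in number, the end converges to one cover of one orbit. By the curvature bound and elliptic regularity this convergence is smooth.

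Now use a conformal cylindrical coordinate $z=s+it$ on the end. The function $\zeta$ has winding number $W$ and tends to zero, and $\bar\partial\log\zeta$ is bounded. Subtract from $\log\zeta$ a linear function of $t$ to obtain a single-valued function $F$. Solve $\bar\partial F_1=\bar\partial F$ by integrating the mean over $t$ and inverting $\bar\partial$ on the other Fourier modes. Then $|F_1(z)-F_1(z')|\le C(1+|z-z'|)$. The holomorphic function $F-F_1$ has real part at most $C(1+|s|)$, so it extends over the puncture. Consequently
\[
 |\zeta(z)|\le e^{C(1+|z-z'|)}|\zeta(z')| .
\]

On a negative end choose $s_n\to-\infty$ such that the maximum of $|\zeta|$ on $\{s\le s_n\}$ is attained at $s_n$. The normalized translates of $\zeta$ subconverge to a nowhere zero solution $\Phi$ of
\[
 \Phi_s+i\Phi_t+S(t)\Phi=0
\]
along the asymptotic orbit. It has winding number $W$, grows at most exponentially and is bounded for $s\le0$. Hence it is a finite sum of terms $e^{\mu s}v(t)$ with $\mu\ge0$, where $v$ is a periodic solution of $\dot v=i(S+\mu)v$. The term which dominates as $s\to-\infty$ has winding number $W$. Since $S+\mu\ge S$, we get $W\ge\rho$. Similarly $W\le\rho$ on a positive end.

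Finally, $w$ is a $(1,0)$-form on $\Sigma$, and the number of its zeros is $\sum_+W-\sum_-W-\chi(\Sigma)\ge0$. This gives \eqref{wind}.
\end{proof}

\section{Curves in a stretched collar}\label{s4}

Put $Y$ inside a large ball and identify the ball with $\CP\setminus D$, where $D$ is a line. A collar $[-\ve_0,\ve_0]\times Y$ carries the form $\omega|_Y+d(s\lambda)$; we take $4K\ve_0\le1$. Put $\psi(a)=\ve_0/(1-2K^2\ve_0a)$ for $a\le0$. For large $n$ choose a diffeomorphism $\varphi_n:[-n,n]\to[-\ve_0,\ve_0]$ with $\varphi_n'\ge2K^2\varphi_n^2$ which equals $\psi(a-n)$ for $a\ge1$ and $-\psi(-a-n)$ for $a\le-1$. The substitution $s=\varphi_n(a)$ carries $J$ to the collar, and by \eqref{dlam} the symplectic form of $\CP$ satisfies there
\begin{equation}\label{tame}
 \omega(v,Jv)\ge\tfrac12\bigl(|w(v)|^2+\varphi_n'\,|\eta(v)|^2\bigr).
\end{equation}
Extend $J$ to a tame structure $J_n$ on $\CP$ which is independent of $n$ outside the collar and for which $D$ is holomorphic. The same construction applies to perturbations, with uniform constants.

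By Gromov's existence and compactness theorems \cite{Gro}, through any $d(d+3)/2$ points there passes a closed $J_n$-holomorphic curve in the class $d[D]$ whose components have total genus at most $d^2$. We call such curves \textbf{curves of degree $d$}. Curves of degree $1$ are embedded spheres, called \textbf{lines}.

By \eqref{tame}, a curve of degree $d$ has action $O(d)$ in the collar and length $O(d)$ near both ends of it. Consider a disc in such a curve whose boundary lies in the collar, and which contains a point at distance at least $2$, in the coordinate $a$, from the heights of its boundary. After decreasing $\hbar$,
\begin{equation}\label{disc}
 \text{the symplectic area of this disc is at least }\hbar .
\end{equation}
Indeed, either $a$ attains an extremum on it, or it crosses a unit slab at an end of the collar, where $\varphi_n'$ is bounded below.

Let $C_n$ be curves of degree $d$. Their \textbf{limit at the heights $b_n$} is the limit of a subsequence of their translates by $-b_n$. It exists whenever $\bar\ell_n(b_n)$ is bounded. We always assume $n-|b_n|\to\infty$, with one exception: the \textbf{top limit} is taken at $b_n=n$ and cut off at a regular negative height.

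\begin{lemma}\label{top}
Every limit has finite topological type. There is a constant $\Theta_d$ with the following property. If $\Sigma$ is a union of components of finitely many limits, other than the top one, taken at mutually diverging heights, then $-\chi(\Sigma)\le\Theta_d$.
\end{lemma}

\begin{proof}
A limit has finitely many components: finitely many meet a given slice, and each of the others attains an extremum of $a$ and has action at least $\hbar$.

Let $\Sigma_0\subset\Sigma$ be a compact subsurface whose complement has no relatively compact components. Remove small discs about its $N$ nodes and embed the rest in the domain of $C_n$. Among the complementary components, only discs and spheres have positive Euler characteristic. There are at most $d$ spheres, and at most $N$ discs attached at the nodes. For large $n$, a disc attached along $\partial\Sigma_0$ extends far from its boundary and satisfies \eqref{disc}. Therefore
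\[
 -\chi(\Sigma_0)\le-\chi(C_n)+2d+d\,\omega(D)/\hbar\le\Theta_d .
\]
Exhausting the components by such subsurfaces proves both assertions. For the top limit one adds the number of its boundary circles to the estimate.
\end{proof}

\begin{propos}\label{length}
For each $d$ there is $M_d$ such that, for $Y$ and all sufficiently close perturbations and for all large $n$, every curve of degree $d$ has $\ell\le M_d$ throughout the collar.
\end{propos}

\begin{proof}
Take curves $C_n$ for a sequence of perturbations converging to $Y$, with $n\to\infty$. It suffices to bound their lengths along a subsequence. All their limits are curves in $\bR\times Y$.

By Lemma~\ref{top} and Proposition~\ref{ends}, the length of the top limit tends to some $P_0\in\Lambda$ as $a\to-\infty$. Put $b_n^0=n$. Suppose that we have found heights $b_n^j$ at which the limit has length tending to $P_j\in\Lambda$ as $a\to-\infty$. Choose $\delta_j>0$ smaller than the distance from $P_j$ to the rest of $\Lambda$. Choose $R_j$ so that this limit has $|\bar\ell-P_j|<\delta_j/2$ at heights at most $-R_j$. Let $b_n^{j+1}$ be the greatest height below $b_n^j-R_j$ at which $|\bar\ell_n-P_j|=\delta_j$. If there is no such height, or if it stays within a bounded distance from $-n$, we stop.

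Otherwise $b_n^j-b_n^{j+1}\to\infty$. The limit at $b_n^{j+1}$ has $\bar\ell(0)\notin\Lambda$, so the union $\Sigma_{j+1}$ of its nontrivial components is not empty. For $a\ge0$ it has $|\bar\ell-P_j|\le\delta_j$. By Proposition~\ref{ends}, its length tends to $P_j$ at $+\infty$ and to some $P_{j+1}\in\Lambda$ at $-\infty$. Periods equal rotation numbers, so \eqref{wind} gives $P_{j+1}\le P_j-\chi(\Sigma_{j+1})$. By Lemma~\ref{top},
\[
 P_j\le P_0+\Theta_d\quad\text{for all }j .
\]
Thus only finitely many collections of asymptotic orbits can occur. By the Stokes formula the actions of the $\Sigma_j$ lie in a finite set of positive numbers. Their sum is $O(d)$, so the process stops. The lengths are then bounded, by construction between the chosen heights and by \eqref{gron} near them.
\end{proof}

Thus limits exist at all heights, for $Y$ and for close admissible perturbations, and their ends converge to closed orbits. In particular, a limit of lines passes through every point of $\bR\times Y$, and $r\ge1$.

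\section{Cohomology classes of curves}\label{s5}

In this section $u$ is a curve without boundary and without trivial components, with finite action, finite topological type and bounded length. Its projection to $Y$ is proper over $Y\setminus\Gamma$. Intersection with the cylinders over loops therefore defines a class $y_u\in H^1(Y\setminus\Gamma)$.

Let $\hat Y$ be the compact manifold obtained by replacing each $\gamma_j$ by the torus of its normal directions. The flow extends smoothly to $\hat Y$. An invariant measure $\mu$ on $\hat Y$ has a homology class, given by $y(\mu)=\int\beta(X)\,d\mu$, where $\beta$ is a closed form representing $y$. Let $\mathbf l_j$ and $\mathbf m_j$ be the longitude and the meridian of the framed tube $N_j$, and put
\begin{equation}\label{ygam}
 y(\gamma_j)=y(\mathbf l_j)+\rho(\gamma_j)\,y(\mathbf m_j).
\end{equation}
For an invariant measure on the $j$-th torus, $y(\mu)$ equals $y(\gamma_j)$ times the mass of $\mu$ divided by the period.

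These definitions and the next lemma apply equally to an admissible perturbation. One then replaces $\Gamma$ by the union of the $\gamma_j'$ and the asymptotic orbits of $u$.

\begin{lemma}\label{pos}
We have $y_u(\gamma_j)\ge0$, and $y_u(\gamma_j)\ge1$ if $u$ meets $\bR\times\gamma_j$. For a finite invariant measure $\mu$ on $Y\setminus\Gamma$ we have $y_u(\mu)\ge0$. The inequality is strict if the projection of $u$ contains a point of $\mathop{\rm supp}\mu\setminus\Gamma$.
\end{lemma}

\begin{proof}
The cylinder over an orbit segment is holomorphic. Its intersections with $u$ are thus isolated and positive, and they persist for nearby segments. Consider orbit segments in $Y\setminus\Gamma$ whose endpoints converge in $Y\setminus\Gamma$. Move the endpoints by a bounded time so that their limits are off the projection of $u$, and close up the segments along a fixed path. This shows that the intersection number of such a segment with $u$ equals $\int\beta+O(1)$, where $\beta$ represents $y_u$. The assertions about $\mu$ now follow from the recurrence and ergodic theorems.

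Given $\ve>0$, take a tube $N$ about $\gamma_j$ so thin that on long orbit segments in $N$ the integral of $\beta$ per turn differs from $y_u(\gamma_j)$ by less than $\ve$. There are arbitrarily long orbit segments in $N\setminus\gamma_j$ whose endpoints converge off $\gamma_j$. Indeed, recurrent points are dense because the flow preserves volume. If one of them has a half-orbit in $N\setminus\gamma_j$, we use its returns. Otherwise we use the maximal segments in $N$ through recurrent points tending to $\gamma_j$; their endpoints lie on $\partial N$. Hence $y_u(\gamma_j)\ge-\ve$. If $u$ meets $\bR\times\gamma_j$ and $N$ is thin enough, these segments meet $u$ on every turn, and $y_u(\gamma_j)\ge1-\ve$.
\end{proof}

\begin{lemma}\label{cont}
Given $M$ and $\ve>0$, every sufficiently close admissible perturbation has the following properties. Each closed orbit $\alpha$ of period at most $M$ lies in some $N_j$, and if it makes $q_\alpha$ turns there, then $|A(\alpha)-q_\alpha A(\gamma_j)|<\ve$. Let $u$ be a curve of the perturbed structure with $\ell\le M$, and let $y\in H^1(Y\setminus\Gamma)$ be the restriction of $y_u$ to the complement of the tubes. Then
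\begin{equation}\label{near}
 |y_u(\gamma_j')-y(\gamma_j)|<\ve,\qquad |u\cdot(\bR\times\alpha)-q_\alpha\,y(\gamma_j)|<\ve,
\end{equation}
where $\alpha\subset N_j$ is any such orbit which is not an asymptotic orbit of $u$.
\end{lemma}

\begin{proof}
The first assertion follows from compactness. Let $\alpha\ne\alpha'$ be two such orbits in $N_j$. The difference of a strand of $\alpha$ and a strand of $\alpha'$ is a nonzero periodic solution, of bounded period, of a linear equation close to the linearized equation along $\gamma_j$. By continuity of the rotation number, the linking number ${\rm lk}(\alpha,\alpha')$ in the framed tube is arbitrarily close to $q_\alpha q_{\alpha'}\rho(\gamma_j)$.

Let $z_{\alpha'}$ be the value of $y_u$ on the meridian of an asymptotic orbit $\alpha'\subset N_j$. The sum of the $|z_{\alpha'}|$ is bounded in terms of $M$. Computing in the homology of $N_j$ with these orbits removed, we find
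\[
 y(\mathbf m_j)=\sum q_{\alpha'}z_{\alpha'},\qquad
 u\cdot(\bR\times\alpha)=q_\alpha\,y(\mathbf l_j)+\sum{\rm lk}(\alpha,\alpha')\,z_{\alpha'} .
\]
The second formula also gives $y_u(\gamma_j')$ if ${\rm lk}(\gamma_j',\gamma_j')$ is read as $\rho(\gamma_j')$. Comparison with \eqref{ygam} yields \eqref{near}.
\end{proof}

\section{Multiplicities of closed orbits}\label{s6}

Fix a close admissible perturbation $Y'$. The coordinate $s=\psi(a)$ turns the component of $\CP\setminus Y'$ containing $D$ into a manifold with a negative cylindrical end, which we call the \textbf{cap}. We choose the almost complex structure generically on the part $U$ of the cap lying outside the collar and outside $D$.

Consider a somewhere injective curve in the cap which meets $U$ and whose ends converge to orbits in the tubes $N_j$. By the transversality theorem \cite[Lecture~7]{Wen}, its Fredholm index is nonnegative. That theorem uses the form of the cylindrical end only near the asymptotic orbits, and there $\lambda'$ is a contact form with Reeb field $X'$.

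\begin{lemma}\label{lines}
There is $\delta>0$, independent of the perturbation, such that if a limit of lines contains the cylinder over a closed orbit $\alpha$, then $A(\alpha)\ge\delta$.
\end{lemma}

\begin{proof}
Let the limit be taken at the heights $b_n$. In a component covering $\bR\times\alpha$ choose a circle of a regular slice, away from the nodes. It covers $\alpha$ with a multiplicity $m$ bounded in terms of $M_1$. It is approximated by circles $c_n$ on the lines. A line is a sphere meeting $D$ once, so $c_n$ bounds a disc $\Delta_n$ disjoint from $D$.

Suppose that $\Delta_n$ adjoins $c_n$ from below. Then it extends far downwards, and its area is at least $\hbar$ by \eqref{disc}. This area equals $\oint_{c_n}(\tau'+\varphi_n\lambda')$, which tends to $mA(\alpha)$. Thus $A(\alpha)\ge\hbar/m$.

It remains to exclude the case where $\Delta_n$ adjoins $c_n$ from above. Then it extends arbitrarily far above $b_n$. Take its limit at its highest point if it does not meet $U$, and its limit in the cap otherwise. A component $\Sigma$ of this limit has genus zero and no positive ends. By positivity of intersections it does not meet $D$. In particular it is not closed, and it has $p\ge1$ negative ends.

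If $\Sigma$ lies in the cylindrical part, then \eqref{wind} and $\rho>0$ give $p\le-\chi(\Sigma)=p-2$, which is false. Otherwise $\Sigma$ meets $U$. Replace it by the underlying somewhere injective curve, again of genus zero. In the framing \eqref{angle} its relative Chern number is zero, because it lies in $\bR^4$. The Conley--Zehnder index of each end is $\lfloor\rho\rfloor+\lceil\rho\rceil\ge1$. Hence its Fredholm index is
\[
 p-2-\sum\bigl(\lfloor\rho\rfloor+\lceil\rho\rceil\bigr)\le-2,
\]
contrary to the generic choice of the structure.
\end{proof}

\begin{lemma}\label{mult}
There is a constant $c$, depending only on $Y$, such that the following holds for each $d$ and each admissible perturbation close enough to $Y$ in terms of $d$. If a limit of curves of degree $d$ is the trivial current $\sum m_\alpha\,\bR\times\alpha$, and if $A(\gamma_j)>0$, then $m_{\gamma_j'}\le cd$.
\end{lemma}

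\begin{proof}
Let $C_n$ be the curves and $b_n$ the heights. All constants in $O(\cdot)$ depend only on $Y$. We apply Lemma~\ref{cont} with $M=\max(M_1,M_d)$ and with $\ve\le1/4$ so small that $\ve\sum m_\alpha\le1$ and that $2\ve$ is less than every nonzero $|A(\gamma_i)|$.

Let $A(\alpha)<0$. Take lines through a point over $\alpha$ at the heights $b_n$, and let $u$ be the union of the nontrivial components of their limit. By Lemma~\ref{lines} this limit contains no cylinder over an orbit of negative action. So $u$ meets $\bR\times\alpha$, and the lines are not components of the $C_n$. The intersections of the two limits over orbits of negative action are isolated, and they persist for large $n$. A line meets $C_n$ exactly $d$ times, all positively. Thus
\begin{equation}\label{bez}
 \sum_{A(\alpha')<0}m_{\alpha'}\;u\cdot(\bR\times\alpha')\le d .
\end{equation}
In particular $m_\alpha\le d$.

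Now let $A(\gamma_i)<0$ and apply this construction to $\alpha=\gamma_i'$. Lemma~\ref{pos} gives $y_u(\gamma_i')\ge1$. By \eqref{near}, $u\cdot(\bR\times\alpha')\ge q_{\alpha'}/2$ for every orbit $\alpha'\subset N_i$ of the current which is not an asymptotic orbit of $u$. The asymptotic orbits of $u$ have total period at most $2M_1$, and those lying in $N_i$ have $m_{\alpha'}\le d$. Together with \eqref{bez} this gives
\[
 \sum_{\alpha\subset N_i}m_\alpha q_\alpha=O(d).
\]
So the tubes with $A(\gamma_i)<0$ contribute $O(d)$ to $\sum m_\alpha A(\alpha)$. The negative terms from all other tubes add up to at least $-1$. The whole sum is the limit of the symplectic area of the part of $C_n$ below $b_n$, and so is at most $d\,\omega(D)$. Hence $m_{\gamma_j'}A(\gamma_j')=O(d)$.
\end{proof}

\begin{propos}\label{class}
For each $j$ and each $\ve>0$ there is $y\in H^1(Y\setminus\Gamma)$ such that $y(\gamma_j)\ge1-\ve$ and $y(\gamma_i)\ge-\ve$ for all $i$.
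\end{propos}

\begin{proof}
Fix $d$ with $d(d+3)/2>cd$, and then a sufficiently close admissible perturbation. Let $x\in\{0\}\times\gamma_j'$. By Lemmas~\ref{pos} and~\ref{cont}, it suffices to find a limit of curves of degree $1$ or $d$ with a nontrivial component through $x$.

If $A(\gamma_j)\le0$, then $A(\gamma_j')<\delta$, and lines through $x$ give such a limit by Lemma~\ref{lines}.

Let $A(\gamma_j)>0$. Take a small holomorphic disc $\Delta$ through $x$ transverse to $\bR\times\gamma_j'$. Let $C_n$ be curves of degree $d$ through $d(d+3)/2$ distinct points of $\Delta$ lying within distance $1/n$ from $x$. Suppose that their limit at height $0$ has no nontrivial component through $x$. Then near $x$ it is $\bR\times\gamma_j'$ with some multiplicity $m$. For large $n$ the local intersection number of $C_n$ with $\Delta$ equals $m$, so $m\ge d(d+3)/2$.

On the other hand, the cylinder over the negative asymptotic orbits of this limit is itself a limit of the $C_n$, at heights tending slowly to $-\infty$. It contains $\bR\times\gamma_j'$ at least $m$ times. Lemma~\ref{mult} gives $m\le cd$, a contradiction.
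\end{proof}

\section{Cross-sections}\label{s7}

\begin{propos}\label{nonull}
No invariant probability measure on $\hat Y$ is homologous to zero.
\end{propos}

\begin{proof}
Let $\mu$ be such a measure. Suppose that its restriction to $Y\setminus\Gamma$ is nonzero, and take a limit of lines through a point over the support of this restriction. The component $u$ through this point is nontrivial, since the point is not periodic. By Lemma~\ref{pos}, $y_u(\mu)>0$, which is impossible.

So $\mu$ lies on the boundary, and $\sum t_j\,y(\gamma_j)=0$ for all $y$, with $t_j\ge0$ not all zero. This contradicts Proposition~\ref{class}.
\end{proof}

Theorem~\ref{th1} now follows from a statement of surface dynamics.

\begin{propos}\label{surf}
Let $X$ span the kernel of an exact nowhere zero $2$-form $\omega$ on a closed connected $3$-manifold $Y$. Suppose that the set of its closed orbits is finite and not empty, and that the conclusion of Proposition~\ref{nonull} holds. Then there are exactly two closed orbits, and $H^1(Y;\bQ)=0$.
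\end{propos}

\begin{proof}
The classes of invariant probability measures form a compact convex set not containing zero. So some integral cohomology class is positive on all of them. By Schwartzman's theorem \cite{Schw,Fri}, the flow on $\hat Y$ has a connected compact cross-section $F$ with $\partial F\subset\partial\hat Y$. Collapse each boundary circle of $F$ to a point. The return map becomes an orientation and area preserving homeomorphism $f$ of a closed surface. Its periodic points are exactly the collapsed circles.

Suppose that the genus is positive. By a theorem of Le Calvez \cite{LC2}, such a homeomorphism with a finite nonempty set of periodic points has a power $f^q$ which fixes these points and is isotopic to the identity relative to them. The trace of a loop in the interior of $F$ under this isotopy, together with its trace under the flow, forms a torus in $Y$. Since $\omega$ is exact and vanishes on the second trace, the first has zero area. Thus $f^q$ has zero mean rotation vector. Such a homeomorphism of a surface of positive genus has infinitely many periodic points \cite{LC1}, a contradiction.

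So the surface is a sphere. By Franks' theorem \cite{Fra}, $f$ has exactly two periodic points. One of them is fixed by the Lefschetz formula, hence so is the other. They correspond to two different closed orbits, and $F$ is an annulus.

An area preserving map of an annulus which is isotopic to the identity and has rational mean rotation number has an interior periodic point \cite{Fra}. Therefore no nonzero class in $H^1(\hat Y;\bQ)$ vanishes on the invariant volume. Every class from $H^1(Y;\bQ)\subset H^1(\hat Y;\bQ)$ does vanish on it, because $\omega$ is exact. Hence $H^1(Y;\bQ)=0$.
\end{proof}

\section{Systems with gyroscopic forces on the sphere}

Following \cite{Kh}, we describe a system with gyroscopic forces by a 4-tuple $(S^2,m,V,\vk)$, where $m$ is the metric, $V$ the potential and $\vk$ the gyroscopic 2-form. Its flow is the Hamiltonian flow of the total energy on $T^*S^2$, with the pull-back of $\vk$ added to the canonical form. Let $Y$ be a component of a regular energy level. Its projection is the region of possible motions $\mathcal D$. Conjugate points are those of the action integral with fixed time, whose second variation is defined even if $\vk$ is not exact.

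\begin{theorem}\label{th2}
Suppose that every motion on $Y$ has a pair of conjugate points. If $\mathcal D=S^2$, suppose also that $\vk$ has no zeros. Then $Y$ carries exactly two or infinitely many periodic motions. There are infinitely many unless $\mathcal D$ is a disc or the sphere.
\end{theorem}

\begin{proof}
If $\mathcal D\ne S^2$, remove a point outside $\mathcal D$. The form $\vk$ becomes exact, and a shift of the momenta embeds $Y$ in $T^*\bR^2=\bR^4$. The vertical planes go to a constant Lagrangian plane.

Let $\mathcal D=S^2$. By Moser's theorem we may assume that $\vk$ is a constant multiple of the round area form. The level $Y$ lies in the complement of the zero section, which is $SO(3)\times(0,\infty)$ with the form $d(s\alpha_1+\kappa\alpha_3)$. Here $\alpha_1,\alpha_2,\alpha_3$ is an orthonormal left invariant coframe and $\kappa$ is a constant. Right translation by a suitable rotation about the second axis, depending on $s$, transforms $s\alpha_1+\kappa\alpha_3$ into $\sqrt{s^2+\kappa^2}\,\alpha_3$. So this complement embeds symplectically in $(\bR^4\setminus0)/\pm1$. The preimage $\tilde Y\subset\bR^4$ of $Y$ is a 3-sphere. In the first case we put $\tilde Y=Y$.

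In both cases the energy increases outwards, and the field of vertical planes has zero Maslov class on $\tilde Y$. The angle \eqref{angle} is the Maslov angle of the Lagrangian plane spanned by $X$ and $v$. Up to a bounded error, its increment is therefore $\pi$ times the number of intersections of this moving plane with the vertical one. All intersections are positive because the kinetic energy is positive definite. By the Sturm alternation theorem \cite{Arn} and the Morse index theorem, their number differs from the Morse index of the motion by a bounded amount.

By compactness of $Y$ there is $T_0$ such that the second variation has a negative direction on every time interval of length $T_0$. So the Morse index grows at least linearly, uniformly on $Y$, and $\tilde Y$ is positive.

If $\mathcal D\ne S^2$, we apply Theorem~\ref{th1} and note that $H^1(Y;\bQ)\ne0$ unless $\mathcal D$ is a disc. Let $\mathcal D=S^2$ and let the closed orbits be finite in number. A measure homologous to zero on the blow-up of $Y$ would lift to such a measure for $\tilde Y$, contrary to Proposition~\ref{nonull}. Hence Proposition~\ref{surf} applies to $Y$ itself.
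\end{proof}

For flows of given curvature we obtain the following.

\begin{corol}
Let $S^2$ carry a metric of Gaussian curvature $\mathcal K$, and let $f$ be a positive function with $\mathcal K+f^2>|df|$. Then there are exactly two or infinitely many closed curves of geodesic curvature $f$. In particular, this holds for each constant $f>0$ with $f^2>-\min\mathcal K$.
\end{corol}

Indeed, the normal component of a vector of $\xi$ satisfies $\ddot y+(\mathcal K+f^2-df(\mathbf n))y=0$, where $\mathbf n$ is the unit normal of the curve. So every vector crosses the line $y=0$ positively within a bounded time. The sphere $\tilde Y$ is therefore positive, and the preceding proof applies.

\section{Periodic motions of a rigid body}

Consider a body with a fixed point and principal moments of inertia $I_1\le I_2\le I_3<I_1+I_2$. Let $\nu$ be the vertical unit vector in the body and $V(\nu)$ any smooth potential. For a momentum constant $k\ne0$, the reduced system is a system with gyroscopic forces on the Poisson sphere, and its gyroscopic form has no zeros \cite{Kh}. Let $\Delta$ be the Laplace operator of the unit sphere.

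\begin{theorem}\label{th3}
Let $Y$ be a component of a regular energy level of the reduced system, and suppose that
\begin{equation}\label{fast}
 k^2+(I_2+I_3)\,\Delta V>0
\end{equation}
on its region of possible motions. Then $Y$ carries exactly two or infinitely many periodic motions, and infinitely many unless this region is a disc or the whole sphere.
\end{theorem}

\begin{proof}
Let $\mathfrak h$ be the form of the mechanical connexion, $\tilde K$ the reduced kinetic energy and $\tilde V_k$ the amended potential \cite{Kh}. With $C=I\nu\cdot\nu$, the Lagrangian on $SO(3)$ is
\[
 L=\bigl(\tilde K-\tilde V_k+k\,\mathfrak h\bigr)+\frac C2\Bigl(\mathfrak h-\frac kC\Bigr)^2 .
\]
The first bracket gives the action of the reduced system. The last term is nonnegative and vanishes on a motion with momentum $k$. So it suffices to find a variation with fixed ends on which the second variation of $\int L\,dt$ is negative.

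Vary a motion $Q(t)$ by rotating the body through the vector $\epsilon z(t)$, where $z(t)$ lies in the horizontal plane of the space, identified with $\bC$. Transported to space by $Q(t)$, the angular velocity in the body changes by $\epsilon\dot z-\frac12\epsilon^2z\times\dot z+O(\epsilon^3)$. The vector $z\times\dot z$ is vertical, and the vertical component of the angular momentum is $k$. The point $\nu$ moves along a great circle with speed $|z|$. Adding the second variations for $z$ and $iz$, we get
\[
 \int\Bigl((I_1+I_2+I_3-C)\,|\dot z|^2-2k\im(\bar z\dot z)-\Delta V\,|z|^2\Bigr)dt .
\]
The first coefficient is at most $B=I_2+I_3$. For $z=e^{ikt/B}\sin(\pi t/T)$ on $[0,T]$ this integral is at most
\[
 \int_0^T\Bigl(\frac{\pi^2B}{T^2}\cos^2\frac{\pi t}T-\Bigl(\frac{k^2}B+\Delta V\Bigr)\sin^2\frac{\pi t}T\Bigr)dt .
\]
By \eqref{fast} it is negative for large $T$. So every motion has conjugate points, and Theorem~\ref{th2} applies.
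\end{proof}

For a heavy body of weight $P$ whose centre of mass is at distance $l$ from the fixed point, $V$ is linear in $\nu$ and $\Delta V=-2V\ge-2Pl$.

\begin{corol}
For a heavy rigid body with any position of the centre of mass, the conclusion of Theorem~\ref{th3} holds on every regular energy level if
\[
 k^2>2(I_2+I_3)Pl .
\]
For any $k\ne0$ it holds on every regular level of nonpositive energy.
\end{corol}

For a Lagrange top with $I_2=I_3$, the last inequality is the classical condition of stability of the upright rotation.

\end{document}
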